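\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IH}{\mathbf{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\bb}{\mathsf{b}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{Hyperbolic $3$-Manifolds, the $6$-Sphere, and Negative Einstein Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
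We prove that the standard $6$-sphere carries infinitely many pairwise non-homothetic Einstein metrics of negative scalar curvature. On most of their volume, these metrics are close to a product of two hyperbolic $3$-manifolds. The topology of the product is removed by gluing in the Atiyah-Hitchin metric along a surface and the Riemannian Schwarzschild metric along two circles.
\end{abstract}

\tableofcontents

\section{Introduction}

In dimensions up to four, Einstein metrics are closely tied to topology. A closed real-hyperbolic $4$-manifold has essentially one Einstein metric \cite{BCG95}, and an extended graph $4$-manifold has none \cite{DiC24}. Albanese and Di Cerbo \cite{AD23} turned these two facts into obstructions to the existence of complex structures. From dimension five onwards, it is not known whether an Einstein metric of negative scalar curvature restricts the topology of a closed manifold at all. The simplest test case is the sphere, and it lies far from the standard sources of such metrics. Besides locally symmetric spaces and the Aubin-Yau theorem, the basic source is the following.

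\begin{theorem}[Anderson \cite{And06}, Bamler \cite{Bam12}]\label{AB}
Every sufficiently long Dehn filling of a finite volume real-hyperbolic $n$-manifold with toral cusps, $n\geq 3$, admits an Einstein metric of negative scalar curvature.
\end{theorem}

Fine and Premoselli \cite{FP20} and Hamenst\"adt and J\"ackel \cite{HJ24} obtained further examples on branched covers of hyperbolic manifolds. These manifolds, like those in Theorem \ref{AB}, are aspherical, while K\"ahler-Einstein manifolds have $b_2>0$. Some manifolds of dimension $4m\geq 8$ carry Einstein metrics of both signs, by work of Catanese and LeBrun \cite{CL97} and of LeBrun and Li \cite{LL26}; the negative metrics there are K\"ahler. As for spheres, they carry metrics of negative Ricci curvature in all dimensions $n\geq3$ \cite{Loh94}, and many of them carry non-round Einstein metrics of positive scalar curvature \cite{Boh98, BGK05}. We refer to \cite{LeB26} for a recent survey. To our knowledge, no sphere of any dimension was known to admit a negative Einstein metric. Our \emph{main} result provides one.

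\begin{theoremA}
There is a sequence of Riemannian metrics $G_d$ on the standard sphere $S^6$ such that
\[
\Ric(G_d)=-2G_d,\qquad \Vol(S^6,G_d)\longrightarrow\infty.
\]
\end{theoremA}

Thus $S^6$ has Einstein metrics of both signs, and the negative ones meet infinitely many components of its Einstein moduli space, see Remark \ref{moduli}.

The construction imitates the identity $S^6=\partial(D^3\times D^4)$. We replace $D^3$ by a hyperbolic $3$-manifold $B$ with totally geodesic boundary, which has the homology of a handlebody of genus two. We replace $D^4$ by an acyclic $4$-manifold $W$, whose boundary $F$ is a long Dehn filling of a hyperbolic $3$-manifold. Geometrically, $W$ is a quotient $(F\times\IR)/\IZ_2$ in which two nearby singular points have been traded for one Atiyah-Hitchin manifold, at the cost of a change in the filling slope. The boundary $Z$ of a flat $W$-bundle over $B$ is then almost Einstein, and we perturb its metric to an Einstein metric. Surgery on two very short circles turns $Z$ into $S^6$, and we carry out this surgery with the Schwarzschild metric.

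Section \ref{2} sets up the equation, and Section \ref{3} treats the linear theory of the two Ricci-flat models. The topology is in Section \ref{4}, and the two gluing steps are in Sections \ref{5} and \ref{6}.

Several of the ideas come from elsewhere. The use of the Atiyah-Hitchin manifold to fill in a collapsed circle bundle modulo an involution is due to Sen \cite{Sen97}, and it was made rigorous on the $K3$ surface by Foscolo \cite{Fos19}. Ricci-flat black holes occur as bubbles in Ozuch's recent construction of positive Einstein $4$-manifolds \cite{Ozu26}. Our treatment of the Schwarzschild metric adapts the four-dimensional computation of Sarbach and Tiglio \cite{ST01}; master equations in all dimensions were found by Kodama and Ishibashi \cite{KI03}.

\section{Einstein Metrics and Weighted Norms}\label{2}

This section contains the analytic generalities used in both gluing steps. Throughout the paper, $C$ and $c$ are positive constants independent of the gluing parameters, and $a\asymp b$ means $cb\leq a\leq Cb$. On functions, $\Delta=-\nabla^*\nabla$.

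Fix $\kappa\in(0,1]$. For a metric $g$ on a closed $6$-manifold and a symmetric $2$-tensor $h$, put
\[
f=\Ric(g)+2\kappa g,\quad Lh=\nabla^*\nabla h-2\mathring{R}h,\quad \bar h=h-\tfrac12(\tr h)g,\quad \bb_g h=\dv \bar h,
\]
where $\mathring R$ is the usual action of curvature, with $\mathring Rg=\Ric(g)$. Define
\[
\cS(G)=\int(\mathrm{scal}_G+8\kappa)\,dv_G,\qquad \cA(G,g)=\cS(G)-\frac12\int|\bb_gG|_g^2\,dv_g.
\]
The critical points of $\cS$ are the metrics with $\Ric(G)=-2\kappa G$. The variation formulas in \cite[1.174]{Bes87} give
\begin{equation}\label{Psi}
\partial_G\cA(g+h,g)[k]=-\int\langle\Psi(h),\bar k\rangle\,dv_g,\qquad \Psi(h)=f+\tfrac12Lh+Q(h).
\end{equation}
Here $Q(h)$ is a sum of contractions of $f\otimes h$, $h\otimes\nabla^2h$, $\nabla h\otimes\nabla h$, $\Rm\otimes h\otimes h$ and $\kappa h\otimes h$, with coefficients depending smoothly on $h$.

A \emph{scale function} is a smooth function $0<\rho\leq\kappa^{-1/2}$ with $|\nabla^j\rho|\leq C_j\rho^{1-j}$ and $|\nabla^j\Rm|\leq C_j\rho^{-2-j}$. Write $D(x,r)$ for metric balls and $D_x=D(x,c\rho(x))$, with $c$ small and fixed. After pulling back by $\exp_x$ and dividing lengths by $\rho(x)$, the ball $D_x$ has uniformly bounded geometry. All local elliptic estimates and H\"older norms are taken on these pull-backs, so no injectivity radius bound is needed. Set
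\[
\|h\|_k^2=\sum_{j\leq k}\int\rho^{2j-2}|\nabla^jh|^2.
\]
Integration by parts and the local Sobolev inequality give
\begin{align}
\|h\|_{k+2}&\leq C\big(\|\rho^2Lh\|_k+\|h\|_0\big),\label{elliptic}\\
\rho^j|\nabla^jh|(x)&\leq C\rho(x)\Vol(D_x)^{-1/2}\|h\|_{j+4}.\label{sobolev}
\end{align}
We write $(\cdot,\cdot)$ for the $L^2$ product. If $\sum\chi_i^2=1$, then
\begin{equation}\label{IMS}
(Lh,h)=\sum_i\big(L(\chi_ih),\chi_ih\big)-\sum_i\int|d\chi_i|^2|h|^2,
\end{equation}
and the same holds for $\nabla^*\nabla$. Our manifolds will satisfy the Hardy inequality
\begin{equation}\label{hardy}
\int\rho^{-2}u^2\leq C\int\big(|du|^2+\kappa u^2\big),
\end{equation}
which extends to tensors by Kato's inequality.

\begin{lemma}\label{gauge}
Assume \eqref{hardy}, and assume that $\rho^2|f|+|h|+\rho|\nabla h|$ is sufficiently small. Let $G=g+h$, and regard $\omega=\bb_gh$ as a vector field. Then
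\[
\|\omega\|_1^2\leq C\,\partial_G\cA(G,g)[\Lie_\omega G].
\]
In particular, if $\Psi(h)=0$, then $\Ric(G)=-2\kappa G$.
\end{lemma}

\begin{proof}
Since $\cS$ is invariant under diffeomorphisms, the derivative on the right is
\[
-\int\langle\omega,\bb_g\Lie_\omega G\rangle=\int\Big(|\nabla\omega|^2+2\kappa|\omega|^2-f(\omega,\omega)+\langle\nabla\omega,\overline{\Lie_\omega h}\rangle\Big).
\]
The first two terms control $\|\omega\|_1^2$ by \eqref{hardy}, and the other two are bounded by a small multiple of $\|\omega\|_1^2$. If $\Psi(h)=0$, then $\omega=0$, so $G$ is critical for $\cS$.
\end{proof}

\section{Two Ricci-Flat Models and Their Deformations}\label{3}

We now study $L$ on the two spaces that will be glued in.

Let $(A,g_A)$ be the Atiyah-Hitchin manifold of centred monopoles of charge two. We use the following facts from \cite{AH88, GM86}. It is a complete hyperk\"ahler $4$-manifold with an isometric action of $SO(3)$. It deformation retracts onto an orbit $\mathbb{RP}^2$, and the other orbits have as isotropy the group $\IZ_2^2$ of diagonal matrices. The complement of $\mathbb{RP}^2$ is double covered by a circle bundle over $\{r>\pi\}\subset\IR^3$. In spherical coordinates $(r,\vartheta,\theta)$ and a fibre coordinate $\phi\in\IR/2\pi\IZ$, the deck involution is
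\[
(r,\vartheta,\theta,\phi)\longmapsto(r,\pi-\vartheta,\theta+\pi,-\phi).
\]
Near $\vartheta=0$ and $\vartheta=\pi$, smooth fibre coordinates are $\phi+2\theta$ and $\phi-2\theta$ respectively. Up to an error which decays exponentially with all derivatives, $g_A$ is the Ricci-flat metric
\begin{equation}\label{AH}
\Big(1-\frac2r\Big)g_{\IR^3}+\Big(1-\frac2r\Big)^{-1}(d\phi+2\cos\vartheta\,d\theta)^2.
\end{equation}
In particular $\Rm=O(r^{-3})$. The translations of $\theta$ belong to $SO(3)$, and the $\phi$-circle generates $\pi_1(A)=\IZ_2$.

\begin{lemma}\label{AHlemma}
Let $L=\nabla^*\nabla$ on functions and $1$-forms.
\begin{enumerate}
\item[(a)] Every compactly supported function, $1$-form or symmetric $2$-tensor $h$ on $A$ satisfies $(Lh,h)\geq c\int(|\nabla h|^2+r^{-2}|h|^2)$.
\item[(b)] If a symmetric $2$-tensor $h$ on $A\times\IR^2$ satisfies $Lh=0$ and $|h|\leq Cr^{-b}$ for some $b>0$, then $h=0$.
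\end{enumerate}
\end{lemma}

\begin{proof}
For $0<a<1$, the function $r^{-a}$ is a supersolution of $\Delta+Cr^{-3}$ for large $r$. Suppose that $u\geq0$, $u=O(r^{-b})$ with $0<b<1$, and $\Delta u\geq-Cr^{-3}u$. Comparing with $C'r^{-a}+\eta r^{-b/2}$ and letting $\eta\to0$ gives $u=O(r^{-a})$. We use this improvement twice.

(a) The Hardy inequality of $\IR^3$ on the end, together with the Poincar\'e inequality on a compact set, gives $\int r^{-2}|h|^2\leq C\int|\nabla h|^2$. This settles all cases except that of trace-free tensors. These form the bundle $\Lambda^+\otimes\Lambda^-$. Since $\Lambda^+$ is trivialized by the K\"ahler forms, $L$ is the Hodge Laplacian on three copies of $\Lambda^-$, so $L\geq0$. The curvature term is a compact perturbation of $\int|\nabla h|^2$. It therefore suffices to show that a closed anti-self-dual form $\omega$ with $\int(|\nabla\omega|^2+r^{-2}|\omega|^2)<\infty$ vanishes.

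Local estimates give $\omega=O(r^{-1/2})$. The refined Kato inequality $|\nabla\omega|^2\geq\frac32|d|\omega||^2$ of \cite{Sea91} gives $\Delta|\omega|^{1/2}\geq-Cr^{-3}|\omega|^{1/2}$ where $\omega\neq0$. Hence $|\omega|+r|\nabla\omega|=O(r^{-7/4})$. We finish as in \cite{Hit00}. A Killing field $\xi$ of the $SO(3)$-action has linear growth, and $\Lie_\xi\omega=d(i_\xi\omega)$ is anti-self-dual. By Stokes' theorem, $\int_{r\leq R}|\Lie_\xi\omega|^2=O(R^{-1/2})$, so $\omega$ is invariant. The isotropy group $\IZ_2^2$ fixes no non-zero $2$-form, so $\omega=0$.

(b) For a cut-off function $\eta$ we have $(L(\eta h),\eta h)=\int|d\eta|^2|h|^2$. By (a), the left side is at least $\int|\partial(\eta h)|^2$, where $\partial$ is the derivative along $\IR^2$. Since $\partial$ commutes with $L$, iteration shows that the integral of $|\partial^jh|^2$ over a ball of radius $R$ is $O(R^{5-2j})$. Thus $h$ is polynomial along $\IR^2$, and being bounded, it is constant along $\IR^2$. On $A$ its decay improves to $O(r^{-3/4})$. For cut-offs at radius $R$ in $A$ we then have $\int|d\eta|^2|h|^2\to0$, and (a) gives $h=0$.
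\end{proof}

The second model is the Riemannian Schwarzschild metric on $S=\IR^2\times S^4$,
\[
g_S=\Big(1-\frac{r_0^3}{r^3}\Big)d\tau^2+\Big(1-\frac{r_0^3}{r^3}\Big)^{-1}dr^2+r^2g_{S^4},\qquad \tau\in\IR/\IZ,\quad r\geq r_0=\frac{3}{4\pi}.
\]
Use Cartesian coordinates $y\in\IR^5$ with $|y|=r$, and put $g_0=d\tau^2+dy^2$. Then $g_S-g_0=O(r^{-3})$. Since $\Delta y_a=O(r^{-4})$, there are harmonic functions $x_a=y_a+O(r^{-2})$ on $S$. Put
\[
\xi_a=\nabla x_a=\partial_{y_a}+O(r^{-3}),\qquad k_a=\Lie_{\xi_a}g_S=O(r^{-4}).
\]
Each derivative improves these bounds by a factor $r^{-1}$. The tensors $k_1,\dots,k_5$ are trace-free, divergence-free and annihilated by $L$. They are linearly independent because $S$ has no parallel vector field.

\begin{lemma}\label{kernel}
If $Lh=0$ on $S$ and $\int(|\nabla h|^2+r^{-2}|h|^2)<\infty$, then $h$ is a linear combination of $k_1,\dots,k_5$.
\end{lemma}

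\begin{proof}
Local estimates give $h=O(r^{-3/2})$, and the barrier $r^{-2}$ improves this to $\nabla^jh=O(r^{-2-j})$. The trace and the divergence of $h$ are harmonic and decay, so they vanish. Hence $h$ solves the linearization of $\Ric=0$. We may assume that $h$ lies in one isotypic component for $SO(5)$. Then $h$ is a finite sum of tensor, vector or scalar spherical harmonics with coefficients on $\IR^2$, and each summand solves the linearized equation, see \cite{KI03}. We first show that each summand has the form $c_1g_S+\Lie_\xi g_S$.

Rescale so that $r_0=1$, and write $g_S=\gamma+r^2g_{S^4}$ and $x=r^{-3}$. Operators applied to the coefficients are those of $(\IR^2,\gamma)$, and $u'$ means $\gamma(du,dr)$. We have $|dr|^2=1-x$ and $\nabla^2r=\frac{3x}{2r}\gamma$.

\emph{Tensor and vector harmonics.} For $h=r^2u\,\mathsf T$, with $\mathsf T$ a transverse trace-free eigentensor on $S^4$, the equation is $\dv(r^4du)=\mu r^2u$ with $\mu>0$. So $u=0$ by the maximum principle. For a coclosed eigenform $\mathsf V$, subtracting a Lie derivative with the same decay leaves $h=r^2(a\otimes\mathsf V+\mathsf V\otimes a)$, where $a=O(r^{-3})$ is a $1$-form on $\IR^2$. The equation is $d^*(r^6da)+\mu r^4a=0$, where $\mu\geq0$ vanishes only if $\mathsf V$ is Killing. Integrating by parts gives $da=0$ and $\mu a=0$. Thus $h$ is a Lie derivative.

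\emph{Scalar harmonics of degree $j\geq2$.} Let $\mathsf Y$ have eigenvalue $\mu=j(j+3)\geq10$. Subtracting a Lie derivative with the same decay, we reach the Regge-Wheeler gauge
\[
h=(H+2r^2u\,g_{S^4})\mathsf Y,
\]
with $H$ a symmetric tensor on $\IR^2$. Write $H_{rr}=H(\nabla r,\nabla r)$. The trace-free spherical, the mixed, and the spherical trace components of the equation are
\begin{equation}\label{RW}
\begin{gathered}
\tr H=-4u,\qquad \dv(r^2H)=2r^2du+4ru\,dr,\\
r^2\Delta u=(\mu-2-10x)u-4ru'+H_{rr}.
\end{gathered}
\end{equation}
For any warped product $\gamma+r^2g_{S^4}$, the function $\mathfrak m=r^3(1-|dr|^2)$ and the $\IR^2$-block $\mathsf G$ of the Einstein tensor satisfy $d\mathfrak m=\frac12r^4(\mathsf G-(\tr\mathsf G)\gamma)(\nabla r)$. The derivatives of $\mathsf Y$ add $\frac{\mu}{2r^2}(H-2u\gamma)$ to the linearization of $\mathsf G$. Let $\dot{\mathfrak m}$ be the variation of $\mathfrak m$, and put
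\[
\zeta=\dot{\mathfrak m}+\tfrac\mu2r^3u=r^3(H_{rr}-2ru'+\Lambda u),\qquad \Lambda=\tfrac12(\mu-4)+5x.
\]
The linearized identity then reads
\begin{equation}\label{zeta}
d\zeta=-\tfrac\mu4r^2\big(H(\nabla r)-2r\,du\big),\qquad\text{whence}\qquad \zeta+\tfrac4\mu r\zeta'=r^3\Lambda u.
\end{equation}
Taking the divergence and using \eqref{RW} gives $\Delta\zeta+2\zeta'/r=\frac\mu4r\Theta u$, where $\Theta=2\mu-8-10x$. Therefore
\begin{equation}\label{master}
\mathcal D\zeta:=\Delta\zeta+\frac2r\zeta'-\frac\Theta\Lambda\Big(\frac{\zeta'}{r}+\frac{\mu\zeta}{4r^2}\Big)=0.
\end{equation}
As $\Theta,\Lambda>0$, we have $\mathcal D1<0$, while $\mathcal Dr^2\to-\mu-2$ at infinity. So $w=1+cr^2$ satisfies $\mathcal Dw<0$ for small $c$. Since $\zeta=O(r)$, the maximum principle for $\zeta/w$ gives $\zeta=0$. Then \eqref{zeta} and \eqref{RW} give $u=0$ and $H=0$.

\emph{Degree one.} Here $\mu=4$, and $h$ can be put in the same form. This form is preserved by the vector fields $-r^2\mathsf Y\nabla v+v\nabla^{S^4}\mathsf Y$, with $v$ a function on $\IR^2$. Such a field changes $\tr H+4u$ by $-2r^2\mathcal Dv$ and $\zeta$ by $-5v$, where now $\mathcal Dv=\Delta v+4v'/r+2v/r^2$. So we can arrange locally that $\tr H=-4u$, and then \eqref{RW}--\eqref{master} hold. A second change, with $v=\zeta/5$, gives $\zeta=0$ and hence $h=0$.

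\emph{Degree zero.} Here $\dot{\mathfrak m}$ is constant, and we make it zero by subtracting a multiple of $g_S$. Locally on $\{r>1\}$, choose a gauge with $u=0$ and $H(\partial_r,\partial_\tau)=0$. Then $H_{rr}=0$, so $H=w(1-x)d\tau^2$. The trace-free part of $\mathsf G=0$ gives $w'=0$, so $H$ comes from a reparametrization of $\tau$.

In the last two cases we have solved $\Lie_\xi g_S=h-c_1g_S$ only locally on $\{r>1\}$. This equation implies
\begin{equation}\label{prolong}
\nabla^2\xi=\Rm*\,\xi+\nabla h*1,
\end{equation}
where $*$ denotes a universal contraction. Along any path in $S$, this is a linear ordinary differential equation for $(\xi,\nabla\xi)$. Local Killing fields of $S$ extend globally \cite{Nom60}. Hence $\xi$ continues along every path in $\{r>1\}$, and its monodromy around the $\tau$-circle is a global Killing field. Shrinking the circle to a point of $\{r=1\}$, we see from \eqref{prolong} that this field has zero $1$-jet there, and so vanishes. The same equation shows that $\xi$ extends smoothly to $S$.

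Thus the original tensor is $h=c_1g_S+\Lie_\xi g_S$. Integrating \eqref{prolong} along radial geodesics shows that $\nabla\xi$ is bounded and $\nabla^2\xi=O(r^{-3})$. It follows that $\xi=My+b+O(r^{-1})$ for a constant matrix $M\colon\IR^5\to\IR^6$ and a constant vector $b$. Since $h$ decays, its $\tau\tau$-component gives $c_1=0$, and its other components give $M\in\mathfrak{so}(5)$. After subtracting a Killing field and a combination of the $\xi_a$, we have $\xi\to0$. Finally $\nabla^*\nabla\xi=0$, because $\bb_{g_S}h=0$. The maximum principle gives $\xi=0$.
\end{proof}

\section{Hyperbolic $3$-Manifolds and the $6$-Sphere}\label{4}

Here we construct $B$, $F$, $W$ and $Z$. They depend on a large integer $d$ coprime to $6$.

Let $K\subset S^3$ be the knot $10_{99}$. It is hyperbolic and fully amphichiral, and its Alexander polynomial is $(t^2-t+1)^4$, see the tables in \cite{Kaw96}. Let $E=S^3\setminus K$, with meridian $m$ and longitude $l$. By Mostow-Prasad rigidity, there is an isometry $\sigma$ of $E$ with $m\mapsto m$ and $l\mapsto-l$. In particular $m\perp l$ on the cusp torus.

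As in \cite{Kaw79}, $\sigma$ is a free involution which acts on the cusp torus as a glide reflection by $m/2$. Indeed, $\sigma^2$ extends to a periodic map of $S^3$ fixing $K$ pointwise, so it is trivial by the Smith conjecture. The fixed set of $\sigma$ in $S^3$ is $S^0$ or $S^2$, and it meets $K$ in two points. The case $S^2$ is excluded because $E$ contains no totally geodesic twice-punctured sphere.

Let $\Pi=\pi_1(E/\sigma)$, and let $\Pi'$ be the commutator subgroup of $\pi_1(E)$. We also write $\sigma\in\Pi$ for a peripheral glide reflection with $\sigma^2=m$. Then $\Pi=\Pi'\rtimes\langle\sigma\rangle$. Moreover $\sigma$ normally generates $\Pi$, since $m$ normally generates $\pi_1(E)$. All of this remains true if $\sigma$ is replaced by $\sigma l$.

Let $E_d$ be the $d$-fold cyclic cover of $E$. Its deck group over $E/\sigma$ is $\IZ_2\times\IZ_d$, generated by $\iota=\sigma^d$ and $\delta=\sigma^2$. The cusp of $E_d$ is
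\[
ds^2+\tfrac14e^{2s}(d\theta^2+\eps^2d\phi^2),\qquad s\leq s_d,\quad\theta,\phi\in\IR/2\pi\IZ,
\]
where $e^{s_d}\asymp d$ and $\eps=|l|/(d|m|)\asymp d^{-1}$. In these coordinates
\[
\iota(\theta,\phi)=(\theta+\pi,-\phi),\qquad\delta(\theta,\phi)=(\theta+2\pi/d,\phi).
\]
From now on we put $\beta=\eps^{3/2}$.

\begin{lemma}\label{base}
For large $d$ there is a compact oriented hyperbolic $3$-manifold $B$, with connected totally geodesic boundary $\Sigma$, and there are simple closed geodesics $\gamma_1,\gamma_2\subset B$, with the following properties.
\begin{enumerate}
\item[(a)] The $\gamma_i$ normally generate $\pi_1(B)$ and form a basis of $H_1(B)=\IZ^2$, and $H_j(B)=0$ for $j\geq2$.
\item[(b)] The geodesic $\gamma_i$ has length $\beta_i\asymp\beta$ and rotation angle $\alpha_i$ with $|\alpha_i|\asymp\eps^{3/4}$.
\item[(c)] The volume of $B$ is bounded, and $\Sigma$ has a collar of fixed width. In the double of $B$, the injectivity radius is bounded below outside the Margulis tubes of the $\gamma_i$ and their mirror images. These tubes miss the collar, and their radii tend to infinity.
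\end{enumerate}
\end{lemma}

\begin{proof}
Take a handlebody of genus two and a link representing a free basis of its fundamental group. By a theorem of Myers \cite{Mye93}, the link can be chosen so that its exterior is irreducible, boundary-irreducible, atoroidal and anannular. By Thurston's hyperbolization theorem, the complement $B_\infty$ is hyperbolic with two cusps and totally geodesic boundary. The meridians $\mu_i$ and longitudes $\nu_i$ form a basis of $H_1(B_\infty)=\IZ^4$.

Let $B$ be the filling along the slopes $\mu_i+P\nu_i$, where $P=\lfloor d^{3/4}\rfloor$. Its cores $\gamma_i$ are homotopic to $\nu_i$. Killing $\nu_i$ in $\pi_1(B)$ also kills $\mu_i$, and hence the whole group. Together with $\chi(B)=-1$, this gives (a). The hyperbolic Dehn filling theorem, applied to the double, gives the metric and (c). The logarithmic holonomies $u_i,v_i$ of $\mu_i,\nu_i$ satisfy $u_i+Pv_i=2\pi\sqrt{-1}$, and $u_i/v_i$ tends to a non-real number \cite{NZ85}. Thus $|\mathrm{Re}\,v_i|\asymp P^{-2}$ and $|\mathrm{Im}\,v_i|\asymp P^{-1}$, which is (b).
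\end{proof}

Fix a small $t_1>0$ such that the collar has width more than $2t_1$. Its metric is $dt^2+\cosh^2t\,g_\Sigma$.

Let $E_d^+=E_d\setminus\{s\leq0\}$. Enlarge $E_d^+\times\IR$ by adding a circle at $s=0$ for every $t\neq0$, with smooth coordinates $(se^{\sqrt{-1}\theta},t,\phi\pm2\theta)$ for $\pm t>0$. The involution $(\iota,-t)$ acts freely on this space. Write
\[
(t,s)=(\varrho\cos\vartheta,\varrho\sin\vartheta),\qquad\varrho=\eps r.
\]
For small $\varrho$, this identifies our space and its involution with the circle bundle and the involution of Section \ref{3}. So we may take the quotient and replace $\{\varrho\leq10\eps\}$ by $\{r\leq10\}\subset A$. Let $W$ be the part $\{|t|\leq2t_1\}$ of the result. Its boundary $F$ is a Dehn filling of $E_d$, and $\delta$ extends to an action of $\IZ_d$ on $W$.

\begin{lemma}\label{acyclic}
The manifold $W$ is acyclic. Let $N=E_d/\iota$. After replacing $\sigma$ by $\sigma l$ if necessary, $\pi_1(W)$ is a quotient of $\pi_1(N)=\Pi'\rtimes\langle\sigma^d\rangle$ in which $\sigma^d$ is trivial. In particular, $\pi_1(F)\to\pi_1(W)$ is surjective.
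\end{lemma}

\begin{proof}
By Fox's formula, the first homology of the $d$-fold cyclic branched cover of $K$ has order $|e^{\pi\sqrt{-1}d/3}-1|^8=1$. So $E_d$ is a homology circle. The map $N\to S^1$ which kills $\Pi'$ and sends $\sigma^d$ to a generator is therefore a homology equivalence on double covers. By the Cartan-Leray spectral sequence, it is itself a homology equivalence.

Cut $W$ along $\{s=1\}$. One piece is an interval bundle over a compact core of $N$, and the other is homotopy equivalent to $A\simeq\mathbb{RP}^2$. They meet in an interval bundle over a Klein bottle, whose first homology is $\IZ\sigma^d\oplus\IZ_2l$. The class $l$ is the $\phi$-circle, so it generates $\pi_1(A)$. Hence this group maps isomorphically onto $H_1(N)\oplus H_1(A)$, and $W$ is acyclic by Mayer-Vietoris. By van Kampen's theorem, $\pi_1(N)\to\pi_1(W)$ is onto. Finally, one of $\sigma^d$ and $(\sigma l)^d=\sigma^dl$ is trivial in $\pi_1(A)=\IZ_2$.
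\end{proof}

Let $\widetilde B\to B$ be the $\IZ_d$-cover defined by $\gamma_1,\gamma_2\mapsto1$. Set
\[
Y=(\widetilde B\times W)/\IZ_d,\qquad Z=\partial Y,
\]
where the generator acts on $W$ by $\delta$. Thus $Z$ is the union of an $F$-bundle over $B$ and a $W$-bundle over $\Sigma$. Let $c_i\subset Z$ be a circle which runs once along $\gamma_i$ while $\theta$ increases by $2\pi/d$ in the fibre $F$, with $s$ and $\phi$ constant.

\begin{lemma}\label{sphere}
Surgery on $Z$ along disjoint circles homotopic to $c_1$ and $c_2$, with any framings, gives a manifold diffeomorphic to $S^6$.
\end{lemma}

\begin{proof}
The result $X$ is the boundary of the manifold obtained by attaching two $2$-handles to $Y$. Since $W$ is acyclic, $Y\to B$ is a homology equivalence. By Lemma \ref{base}(a), $X$ bounds an acyclic manifold, so it is a homology sphere.

Since $\pi_1(F)\to\pi_1(W)$ is onto and $\Sigma$ is connected, van Kampen's theorem gives $\pi_1(Z)=\pi_1(Y)$. This group is a quotient of $\Gamma=\pi_1((\widetilde B\times N)/\IZ_d)\subset\pi_1(B)\times\Pi$, and $c_i$ is represented by $(\gamma_i,\sigma^2)$. So $\pi_1(X)$ is a quotient of $\Gamma$ in which $(\gamma_i,\sigma^2)$ and $(1,\sigma^d)$ are trivial. As the $\gamma_i$ normally generate $\pi_1(B)$, the induced map $q\colon\Pi'\to\pi_1(X)$ is onto.

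The map $q$ is unchanged by conjugating its argument by $\sigma^2$ or by $\sigma^d$. As $d$ is odd, the same holds for $\sigma$. Hence $q$ extends to $\Pi$ with $q(\sigma)=1$. But $\sigma$ normally generates $\Pi$, so $\pi_1(X)=1$. Every homotopy $6$-sphere is diffeomorphic to $S^6$, by \cite{KM63} and the $h$-cobordism theorem.
\end{proof}

\section{Atiyah-Hitchin Gluing and Einstein Metrics}\label{5}

Our next goal is an Einstein metric on $Z$. In this section $\kappa=1$. Fix a smooth $\chi\colon\IR\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Define
\[
V=1-\frac{2\eps}{\varrho}\chi\Big(\frac{\varrho}{t_1}\Big),\qquad
a=\chi\Big(\frac{\varrho}{t_1}\Big)\frac t\varrho+\Big(1-\chi\Big(\frac{\varrho}{t_1}\Big)\Big)\,\mathrm{sgn}(t)\,\chi\Big(\frac{4s}{t_1}\Big).
\]
The function $a$ is smooth for $\varrho>0$, odd in $t$, and equal to $\pm1$ on the axis $s=0$. On the $W$-bundle over $\Sigma$, consider
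\begin{equation}\label{ansatz}
V(dt^2+ds^2+\sinh^2s\,d\theta^2)+V^{-1}\eps^2\cosh^2s\,(d\phi+2a\,d\theta)^2+\cosh^2t\,g_\Sigma.
\end{equation}
We modify this in two places. Using $\chi(\varrho/\sqrt\eps)$, we interpolate to $\eps^2g_A+g_\Sigma$ on $\{\varrho\leq\sqrt\eps\}$. On $\{s_d-1\leq s\leq s_d\}$, we interpolate to the product of the hyperbolic metrics of $E_d$ and the collar.

The result is invariant under $(\iota,-t)$ and $\delta$. For $t\geq2t_1$ it is the product of the collar metric with a $\delta$-invariant metric on $F$, so it extends as a local product over the rest of $B$. This defines a metric $g$ on $Z$, with $\Vol(Z,g)\asymp d$. Let $\rho$ be a smooth function which is comparable to $\varrho=\eps r$ on $\{\varrho\leq2t_1\}$ and constant elsewhere.

\begin{lemma}\label{approx}
The function $\rho$ can be chosen to be a scale function, \eqref{hardy} holds, and:
\begin{enumerate}
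\item[(a)] $\rho^{2+j}|\nabla^jf|\leq C_j\eps$ and $\|\rho^2f\|_0^2\leq C\eps^3$;
\item[(b)] in a suitable orthonormal frame at each point, $\Rm$ differs from the curvature tensor of $\IH^3\times\IH^3$ by $O(\eps\rho^{-3})$;
\item[(c)] $\Vol D(x,r)\geq c\,r^4\min(r,\beta)\min(r,\eps)$ for $r\leq\rho(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Near a point with $\varrho=\varrho_0\in[10\eps,t_1]$, divide \eqref{ansatz} by $\varrho_0^2$. Use as coordinates $t$, $se^{\sqrt{-1}\theta}$, $\eps$ times a smooth fibre coordinate, and normal coordinates on $\Sigma$, all divided by $\varrho_0$. The metric becomes a smooth function of the parameters $\eps/\varrho_0$ and $\varrho_0^2$. When the first vanishes, it is a rescaling of $\IH^3\times\IH^3$. When the second vanishes, it is a rescaling of the product of \eqref{AH} with $\IR^2$. Its Einstein error is therefore bounded by a constant times the product of the two parameters. Scaling back, we get $f=O(\eps/\varrho)$ on $\{2\sqrt\eps\leq\varrho\leq t_1\}$, and also (b) there.

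On $\{\varrho\leq2\sqrt\eps\}$, the metric $g$ differs from that of $A\times\IR^2$, scaled by $\eps^2$, by $O(\varrho^2)$ in rescaled $C^j$ norms. So $f=O(1)$ and $\Rm=O(\eps\varrho^{-3})$. This region has volume $O(\eps^{5/2})$. On the rest of $\{s\leq2t_1\}$, over all of $B$, the metric is locally within $O(\eps)$ of $\IH^3\times\IH^3$. The whole set $\{s\leq2t_1\}$ has volume $O(\eps)$. On $\{s_d-1\leq s\leq s_d\}$ the deviation is $O(\eps^2)$, and the volume is $O(\eps^{-1})$. Elsewhere $g$ is locally $\IH^3\times\IH^3$. These bounds hold with all rescaled derivatives, which proves (a), (b) and the claim about $\rho$.

On $\{\varrho\leq t_1\}$, the metric is uniformly equivalent to $\eps^2g_A+g_\Sigma$. This gives (c) there, and Lemma \ref{AHlemma}(a), applied fibrewise to a cut-off of $u$, gives \eqref{hardy}. Elsewhere, the thin parts of $B$ and $F$ are tubes swept out by meridian discs, with cores of length comparable to $\beta$ and $\eps$. So $r$-balls in $B$ and $F$ have volume at least $cr^2\min(r,\beta)$ and $cr^2\min(r,\eps)$ respectively. This gives (c).
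\end{proof}

\begin{lemma}\label{stable}
For large $d$, every symmetric $2$-tensor on $Z$ satisfies $(Lh,h)\geq c\|h\|_1^2$.
\end{lemma}

\begin{proof}
Suppose first that $h$ vanishes on $\{\varrho\leq\eps^{3/4}\}$. Koiso's Bochner formula \cite[12.H]{Bes87} gives, for any metric,
\[
\int|\nabla h|^2\geq\int\langle\mathring Rh-\Ric\circ h,h\rangle.
\]
On $\IH^3\times\IH^3$ we have $\Ric=-2g$, and the eigenvalues of $\mathring R$ are $1$, $0$ and $-2$. Apply the inequality to three quarters of the gradient term. By Lemma \ref{approx}(b),
\[
(Lh,h)\geq\frac14\int\big(|\nabla h|^2+|h|^2\big)-C\eps^{1/4}\|h\|_0^2,
\]
and \eqref{hardy} gives the claim.

Suppose next that $h$ is supported in $\{\varrho\leq\eps^{1/2}\}$, where $g=\eps^2g_A+g_\Sigma$. Then the claim follows from Lemma \ref{AHlemma}(a) on each fibre, since the curvature of $\Sigma$ contributes $O(\eps)\|h\|_0^2$. In general, use \eqref{IMS} with two cut-offs which vary in $\{\eps^{3/4}\leq\varrho\leq\eps^{1/2}\}$ and satisfy $\rho|d\chi_i|\leq C/|\log\eps|$.
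\end{proof}

\begin{theorem}\label{first}
For large $d$, there is a metric $G_Z$ on $Z$ with $\Ric(G_Z)=-2G_Z$ and $\rho^j|\nabla^j(G_Z-g)|\leq C_j\eps^{1/8}$ for all $j$. Lemma \ref{stable} also holds for $G_Z$.
\end{theorem}

\begin{proof}
Let $[h]_k$ be the supremum over $x$ of $\rho(x)^{1/8}$ times the rescaled $C^{k,1/2}$ norm of $h$ on $D_x$. Put
\[
|\!|\!|h|\!|\!|_k=[h]_k+(\beta\eps)^{-1/2}\|h\|_k.
\]
The operator $L$ is invertible by Lemma \ref{stable}. We claim that
\begin{equation}\label{inverse}
|\!|\!|h|\!|\!|_2\leq C|\!|\!|\rho^2Lh|\!|\!|_0.
\end{equation}
Assume $|\!|\!|\rho^2Lh|\!|\!|_0\leq1$. Lemma \ref{stable} and \eqref{elliptic} give $\|h\|_2^2\leq C\beta\eps$. By Schauder estimates, it remains to bound $\rho^{1/8}|h|$.

We have $|\Rm|\leq C(1+\eps\varrho^{-3})$ and
\[
\Delta\varrho^{-1/8}=\Big(-\frac7{64}+O\big(\eps/\varrho+\varrho^2\big)\Big)\varrho^{-17/8}.
\]
So we can fix $r_1$ large and $\varrho_1$ small such that $\varrho^{-1/8}$ is a strict barrier on $\{r_1\eps\leq\varrho\leq\varrho_1\}$ for the inequality $\Delta|h|\geq-C|\Rm||h|-|Lh|$. Outside $\{\varrho<\varrho_1\}$ we have $\Vol(D_x)\geq c\beta\eps$, so local estimates give $|h|\leq C$ there. By the maximum principle,
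\[
\sup_Z\rho^{1/8}|h|\leq C\Big(1+\sup_{\varrho\leq r_1\eps}\rho^{1/8}|h|\Big).
\]
Suppose that the last supremum is unbounded along a sequence $d\to\infty$. Divide lengths by $\eps$, base the spaces where this supremum is attained, and normalize $|h|$ to be $1$ there. A subsequence converges to a non-zero solution of $Lh=0$ on $A\times\IR^2$ with $|h|\leq Cr^{-1/8}$. This contradicts Lemma \ref{AHlemma}(b), and \eqref{inverse} follows.

Since $\beta\eps=\eps^{5/2}$, Lemma \ref{approx}(a) gives $|\!|\!|\rho^2f|\!|\!|_0\leq C\eps^{1/4}$. As $\rho\geq c\eps$, a tensor with $|\!|\!|h|\!|\!|_2\leq C\eps^{1/4}$ has rescaled $C^{2,1/2}$ norm $O(\eps^{1/8})$. On this ball, $h\mapsto\rho^2Q(h)$ therefore has Lipschitz constant $O(\eps^{1/8})$. The contraction principle solves $\Psi(h)=0$, and Schauder estimates bound the higher derivatives. By Lemma \ref{gauge}, $G_Z=g+h$ is Einstein. Passing from $g$ to $G_Z$ changes $(Lk,k)$ by $O(\eps^{1/8})\|k\|_1^2$, which gives the last assertion.
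\end{proof}

\section{Surgery and Einstein Metrics}\label{6}

It remains to perform the two surgeries. The kernel in Lemma \ref{kernel} corresponds to the positions of the two circles, which we choose by a variational argument.

Let $U_i\subset Z$ be the set of points with $s<t_1/4$ lying over the tube of radius one about $\gamma_i$. There $g$ is locally $\IH^3\times\IH^3$. On the universal cover of $U_i$ it is
\[
\sum_{j=1}^2\big(ds_j^2+\sinh^2s_j\,d\theta_j^2+\cosh^2s_j\,dz_j^2\big),
\]
where $j=1$ refers to $B$, and $(s_2,\theta_2,z_2)=(s,\theta,\eps(\phi+2\theta))$. The deck group is generated by $z_2\mapsto z_2+2\pi\eps$ and the time-one map of the Killing field
\[
T=\beta_i\partial_{z_1}+\alpha_i\partial_{\theta_1}+\frac{2\pi}{d}\big(\partial_{\theta_2}+2\eps\,\partial_{z_2}\big).
\]
So $T$ generates a free circle action on $U_i$, whose orbits are homotopic to $c_i$. Put $\beta_p=|T(p)|_g$ and
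\[
\Omega_i=\{p\in U_i:\beta_p\leq2\beta_i\}.
\]
On $\Omega_i$ we have $s_1=O(\eps^{3/4})$ and $s_2=O(\eps^{1/2})$, so $\Omega_i$ is compact. Since $\eps^2=o(\beta)$,
\begin{equation}\label{well}
\min_{\Omega_i}\beta_p=(1+o(1))\beta_i,\qquad\beta_p=2\beta_i\ \text{ on }\partial\Omega_i.
\end{equation}
For $p\in\Omega_i$, choose an orthonormal frame $e_1,\dots,e_5$ of $T(p)^\perp$. Let $\psi_p(\tau,y)$ be the image of $\exp_p(\beta_p\sum y_ae_a)$ under the time-$\tau$ flow of $T$, all with respect to $g$.

\begin{lemma}\label{chart}
For large $d$, the map $\psi_p$ embeds $\IR/\IZ\times\{|y|\leq\eps^{-1/4}\}$ in $U_i$, and
\[
\psi_p^*G_Z=\beta_p^2(g_0+q_p),\qquad|q_p|\leq C\eps^{1/8},\qquad|\partial^jq_p|\leq C_j\eps^{j/2}\quad(j\geq1).
\]
Let $p(t)$ be a path with initial velocity $\beta_p\sum v_ae_a$, where $|v|\leq1$. The frames can be chosen so that, at $t=0$, we have $\partial_t\log\beta_p=O(\eps^{1/2})$ and $\partial_t\partial^jq_p=O(\eps^{(j+1)/2})$. Moreover, the field $\eta=(d\psi_p)^{-1}\partial_t\psi_p$ equals $v$ on $\{y=0\}$ and satisfies $\partial^j\eta=O(\eps^{j/2})$ for $j\geq1$.
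\end{lemma}

\begin{proof}
Work on the universal cover with the metric $\eps^{-2}g$. The field $\eps T/\beta_p$ has unit length at $p$. On the unit ball about $p$ all its derivatives are bounded, because $\eps(|\alpha_i|+d^{-1})/\beta\to0$. The same holds for $\eps^{-2}G_Z$ by Theorem \ref{first}. Hence all the quantities in the statement have bounded derivatives in the variables $(\beta/\eps)(\tau,y,t)$, and $\beta/\eps=\eps^{1/2}$. Along $y=0$ we have $\psi_p^*g=\beta_p^2g_0$ and $\eta=v$. The estimates follow.

Since $dz_1(T)=\beta_i\geq\beta_p/2$, the flow projects the slice $\{\tau=0\}$ injectively into $\{z_1=z_1(p)\}$. The image has diameter $O(\beta\eps^{-1/4})=o(\eps)$, so it misses its translates under $z_2\mapsto z_2+2\pi\eps$. Thus $\psi_p$ is an embedding.
\end{proof}

From now on we divide all lengths by $\beta$, so that $\kappa=\beta^2=\eps^3$. Put $R=\eps^{-1/24}$. For $p=(p_1,p_2)\in\Omega_1\times\Omega_2$, let $X_p$ be obtained from $Z$ by replacing each set $\psi_{p_i}(\{|y|\leq R\})$ with $\{r\leq R\}\subset S$. By Lemma \ref{sphere}, $X_p$ is diffeomorphic to $S^6$. With $b_i=\beta_{p_i}/\beta\asymp1$ and $\chi_R=\chi(r/R)$, define
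\[
g_p=b_i^2\big(\chi_Rg_S+(1-\chi_R)(g_0+q_{p_i})\big)\quad\text{on }\{r\leq2R\},
\]
and $g_p=\beta^{-2}G_Z$ elsewhere.

The new scale function $\rho$ is comparable to $r$ on the two regions $\{r\leq\eps^{-1/4}\}$. Elsewhere it is a smoothing of the minimum of the old one, divided by $\beta$, and the distance to the two orbits. On the two regions, $g_p$ is uniformly equivalent to $g_S$ and $|\Rm|\leq C\rho^{-5}$. Together with Lemma \ref{approx}(c), this gives $\Vol(D_x)\geq c\rho(x)^2$ everywhere. By \eqref{sobolev},
\begin{equation}\label{sup}
\rho^j|\nabla^jh|\leq C\|h\|_{j+4}.
\end{equation}
On the necks $\{R\leq r\leq2R\}$, the $j$-th derivatives of $g_S-g_0$ and of $q_{p_i}$ are $O(R^{-3-j})$. The necks have volume $O(R^5)$. Inside them $f=2\kappa g_p$, and outside them $f=0$. Therefore
\begin{equation}\label{error}
\rho^{2+j}|\nabla^jf|\leq C_jR^{-3},\qquad\|\rho^2f\|_8\leq CR^{-3/2}.
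\end{equation}

Fix a non-zero, compactly supported function $w=w(r)\geq0$ on $S$. The two copies of $S$ give ten linear functionals
\[
\ell_a(h)=\int_Sw\,\langle k_a,h\rangle_{g_S}\,dv_{g_S}
\]
on the symmetric $2$-tensors of $X_p$. The matrix $\ell_a(k_b)$ is positive definite, since the $k_a$ are analytic and independent.

\begin{lemma}\label{reduction}
For large $d$, \eqref{hardy} holds on $X_p$, and there are a smooth tensor $h_p$ and $\lambda\in\IR^{10}$ such that
\begin{equation}\label{reduced}
\partial_G\cA(g_p+h_p,g_p)=\sum\lambda_a\ell_a,\qquad\ell_a(h_p)=0,\qquad\|h_p\|_{10}\leq CR^{-3/2}.
\end{equation}
The solution is unique in a ball of fixed radius, and it depends smoothly on $p$.
\end{lemma}

\begin{proof}
We first prove \eqref{hardy} on $Z$ with $\rho$ replaced by the distance to the orbit of $p_i$. Only points of $U_i$ close to the orbit matter. Let $x$ be a point of the universal cover at distance $D$ from a lift of the orbit. Since $dz_1(T)\geq|T|/2$ along the orbit, the point of this lift with the same $z_1$-coordinate as $x$ is within $3D$ of $x$. The coordinates $(s_j,\theta_j)$ of that point depend only on $z_1(x)$. So on each $4$-dimensional slice $\{z_1,z_2\text{ constant}\}$, the function $3D$ is at least the distance to one point. The Hardy inequality of $\IR^4$ on these slices gives the claim.

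Now use \eqref{IMS} with cut-offs which vary in $\{2R\leq r\leq\eps^{-1/4}\}$ and satisfy $\rho|d\chi_i|\leq C/|\log\eps|$. On the outer piece, apply the claim, Lemma \ref{approx} and Theorem \ref{first}. On the inner pieces, apply the Hardy inequality of $S$. We obtain \eqref{hardy} on $X_p$, and
\begin{equation}\label{garding}
\|h\|_1^2\leq C(Lh,h)+C\int_{r\leq\eps^{-1/4}}\rho^{-5}|h|^2.
\end{equation}

Next we show that if all $\ell_a(h)$ vanish, then
\begin{equation}\label{linear}
\|h\|_{10}+|\lambda|\leq C\Big\|\rho^2\Big(Lh-\sum\lambda_awk_a\Big)\Big\|_8.
\end{equation}
If not, then by \eqref{elliptic} there is a sequence with $d\to\infty$ and $\|h\|_1+|\lambda|=1$ along which the right side tends to zero. On each copy of $S$, a subsequence converges weakly to a solution of $Lh_\infty=\sum\lambda_awk_a$, with $\|h_\infty\|_1<\infty$ and $\ell_a(h_\infty)=0$. Pairing with the $k_b$ shows that $\lambda\to0$, and Lemma \ref{kernel} gives $h_\infty=0$. The part $\{r\geq r_1\}$ of the last integral in \eqref{garding} is $O(r_1^{-3})$, so by Rellich's theorem this integral tends to zero. So does $(Lh,h)$. Thus $\|h\|_1\to0$, a contradiction.

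The linear problem in \eqref{linear} has index zero, so it is uniformly invertible. As the $k_a$ are trace-free, the first equation of \eqref{reduced} says that $\Psi(h_p)$ lies in the span of the $wk_a$. By \eqref{sup} and \eqref{error}, the map $h\mapsto\rho^2Q(h)$, from $\|\cdot\|_{10}$ to $\|\cdot\|_8$, has Lipschitz constant $O(R^{-3}+c)$ on a ball of small radius $c$. The contraction principle, elliptic regularity and the implicit function theorem finish the proof.
\end{proof}

Define $\Phi(p)=\cA(g_p+h_p,g_p)$. A change of frame at $p_i$ acts on $S$ by an isometry which preserves the span of the $\ell_a$. By uniqueness, $\Phi$ is a well-defined smooth function on $\Omega_1\times\Omega_2$.

\begin{lemma}\label{maximum}
For large $d$, the function $\Phi$ has a maximum in the interior of $\Omega_1\times\Omega_2$.
\end{lemma}

\begin{proof}
By \eqref{Psi}, \eqref{error} and \eqref{reduced}, we have $\Phi(p)=\cS(g_p)+O(R^{-3})$. The metrics $g_p$ and $\beta^{-2}G_Z$ differ only on the regions $\{r\leq2R\}$. Up to $O(\kappa R^5)$, the difference of their actions is the total scalar curvature of $g_p$ on the necks.

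On a neck, write $g_p=b_i^2(g_0+e)$. The scalar curvature of $g_0+e$ is the Euclidean divergence of $\dv e-d\tr e$, up to $O(R^{-8})$. The flux of this field through $\{r=2R\}$ is $O(R^4\eps^{1/2})$. At $r=R$ we have $e=(r_0/r)^3(dr^2-d\tau^2)+O(r^{-6})$, so the flux there is $c_0+o(1)$, where $c_0=r_0^3\Vol(S^4)$. Hence
\[
\Phi(p)=\cS(\beta^{-2}G_Z)-c_0(b_1^4+b_2^4)+o(1),
\]
uniformly in $p$. Now apply \eqref{well}.
\end{proof}

\begin{lemma}\label{critical}
For large $d$, we have $\lambda=0$ at every interior critical point of $\Phi$.
\end{lemma}

\begin{proof}
Write $h=h_p$ and $\omega=\bb_{g_p}h$. Lemma \ref{gauge} and \eqref{reduced} give $\|\omega\|_1^2\leq C|\lambda|\|\omega\|_1$, so
\begin{equation}\label{omega}
\|\omega\|_1\leq C|\lambda|.
\end{equation}

Suppose $\lambda\neq0$. Move $p_1$ and $p_2$ as in Lemma \ref{chart}, with $v=\lambda/|\lambda|\in\IR^5\oplus\IR^5$. Identify $X_{p(0)}$ with $X_{p(t)}$ by diffeomorphisms which are the identity of $Z$ outside the regions $\{r\leq3R\}$. In the charts their initial velocity is then $-\eta$ for $r\geq3R$, and we are free to choose it inside. We take it to be $-\xi$, where
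\[
\xi=\chi_R\sum v_a\xi_a+(1-\chi_R)\eta.
\]
A dot will denote the derivative at $t=0$ under this identification. In the charts, $\dot g=\partial_tg_{p(t)}-\Lie_\xi g_p$. This vanishes for $r\geq2R$. For $r\leq R$ it equals $-b_i^2\sum v_ak_a+O(\eps^{1/2})g_S$. On the necks we have $\xi=v+O(R^{-3})$, and both $\dot g$ and the $k_a$ are $O(R^{-4})$. Thus
\[
\dot g=-b_i^2\sum v_ak_a+O(R^{-4})\quad\text{on }\{r\leq2R\},
\]
and the same error bound holds after applying $\rho\nabla$. Since $\bb_{g_S}k_a=0$, we obtain
\[
\int\rho^2|\bb_{g_p}\dot g|^2\leq CR^{-3},\qquad|\dot g|+\rho|\nabla\dot g|\leq C\rho^{-4}.
\]

By \eqref{reduced},
\[
\dot\Phi=\sum\lambda_a\ell_a(\dot g+\dot h)+\partial_g\cA(g_p+h,g_p)[\dot g].
\]
Differentiating $\ell_a(h)=0$ gives $\ell_a(\dot h)=-\dot\ell_a(h)=O(\|h\|_0)$. Writing $\bb_gG=\bb_g(G-g)$, we see that the last term equals
\[
\int\langle\omega,\bb_{g_p}\dot g\rangle+O\Big(\int|\omega|\big(|\dot g||\nabla h|+|\nabla\dot g||h|\big)\Big).
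\]
By \eqref{omega}, this is $O(R^{-3/2}|\lambda|)$. Since $\ell_a(k_b)$ is positive definite on each copy of $S$, we conclude that $\dot\Phi\leq-(c-o(1))|\lambda|<0$. So $p$ is not critical.
\end{proof}

The main theorem now follows.

\begin{proof}[Proof of Theorem A]
Let $d$ be large and coprime to $6$, and let $p$ be the point given by Lemma \ref{maximum}. By Lemma \ref{critical}, $\Psi(h_p)=0$. By Lemma \ref{gauge}, the metric $G_d=\beta^2(g_p+h_p)$ satisfies $\Ric(G_d)=-2G_d$. By Lemma \ref{sphere}, $X_p$ is diffeomorphic to $S^6$. Outside two sets whose volume tends to zero, $G_d$ is uniformly equivalent to the metric $g$ of Section \ref{5}. Hence $\Vol(S^6,G_d)\asymp d$.
\end{proof}

Three comments on the scope of Theorem A are in order.

\begin{remark}\label{moduli}
After rescaling to unit volume, the Einstein constant of $G_d$ is comparable to $-d^{1/3}$. This constant is locally constant on the Einstein moduli space \cite[12.52]{Bes87}. So the metrics $G_d$ lie in infinitely many components, and the unit volume Einstein constants of $S^6$ are unbounded below.
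\end{remark}

\begin{remark}
The Atiyah-Hitchin step cannot be omitted. A product of two closed oriented $3$-manifolds contains two $3$-cycles which meet once, and surgery on circles leaves them intact. In $Z$, the fibre $F$ bounds $W$. The two steps are also visible in the Euler characteristic. The Gauss-Bonnet integrand of $\IH^3\times\IH^3$ vanishes, the Atiyah-Hitchin region contributes $\chi(\Sigma)\chi(A)=-2$, and each Schwarzschild region contributes $2$.
\end{remark}

\begin{remark}
The dimension enters through the use of two hyperbolic $3$-manifolds, whose homology and short geodesics can be prescribed by Dehn filling. The spheres $S^2$ and $S^3$ have no negative Einstein metrics. Our argument does not decide the question for $S^4$, $S^5$, or $S^n$ with $n\geq7$.
\end{remark}

\end{document}
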